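% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification=1200
\NoRunningHeads
\def\F{\Bbb F}
\def\Z{\Bbb Z}
\def\QED{\hfill Q.E.D.}

\topmatter
\title
Pro-$p$ prime decomposition of three-manifolds \\ (The pro-$p$ completion of $\pi_1$, with no hypothesis on coverings)
\endtitle
\toc
\head {} Introduction \endhead
\head 1. Preliminary results on pro-$p$ groups \endhead
\head 2. A Taylor formula for group algebras \endhead
\head 3. Lie powers of the regular module \endhead
\head 4. Ends of torsion-free groups \endhead
\head 5. Virtually free approximations \endhead
\head 6. Ends in the presence of torsion \endhead
\head 7. The duality condition \endhead
\head 8. Torsion elements and finite free factors \endhead
\head 9. The structure of the pro-$p$ completion \endhead
\head 10. Realization by three-manifolds \endhead
\head 11. References \endhead
\endtoc
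\endtopmatter
\document

\head Introduction \endhead

In arithmetic topology a closed orientable three-manifold $M$ plays the part of a number field. The pro-$p$ completion $G$ of $\pi_1(M)$ then plays the part of the Galois group of the maximal unramified $p$-extension. Reznikov [Re, Theorem 10.2] proved that $G$ is a Poincar\'e duality pro-$p$ group of dimension 3 (a $PD_3$ group) if $H_1(M,\F_p)$ has rank at least 4 and no finite covering of $M$ has positive first Betti number. After Agol's theorem [Ag], this hypothesis is of interest only when restricted to $p$-coverings. The problem that remains is to describe $G$ for every $M$.

Three questions arise.
\roster
\item"$\bullet$" {\it Structure}. What can $G$ be when nothing is assumed about $M$ or $p$?
\item"$\bullet$" {\it Ends}. A compatible system of classes in the groups $H_2(\cdot\,,\F_p)$ of the $p$-coverings is a pro-$p$ substitute for an essential sphere. By duality it is an element of $H^1(G,\F_p[[G]])$. Does a nonzero element force $G$ to split?
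\item"$\bullet$" {\it Realization}. Which pro-$p$ groups cannot be told apart from such completions by their finite quotients of any prescribed depth?
\endroster

We answer all three. The tools are:
\roster
\item"$\bullet$" a Taylor formula which integrates double derivations of a group algebra;
\item"$\bullet$" the Magnus embedding, together with a splitting of the Lie powers of the regular module;
\item"$\bullet$" approximation of a pro-$p$ group by virtually free groups;
\item"$\bullet$" cap products with the fundamental class, with coefficients in permutation modules.
\endroster

The main result is a Kneser--Milnor decomposition at the prime $p$. We write $\amalg$ for the free pro-$p$ product.

\proclaim{Theorem 9.2 (Pro-$p$ prime decomposition)}
Let $M$ be a closed connected orientable three-manifold, or more generally an orientable three-dimensional Poincar\'e complex with finitely generated fundamental group. For every prime $p$, the pro-$p$ completion of $\pi_1(M)$ is
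$$G=F\amalg Q_1\amalg\dots\amalg Q_m\amalg P_1\amalg\dots\amalg P_n\qquad(m,n\ge0),$$
where $F$ is a free pro-$p$ group of finite rank, each $Q_i$ is a nontrivial finite cyclic or generalized quaternion group, and each $P_j$ is an orientable $PD_3$ pro-$p$ group. The $Q_i$ and $P_j$ are unique up to order and conjugacy.
\endproclaim

This decomposition need not come from spheres in $M$. Every closed orientable three-manifold is homology cobordant to a hyperbolic one [My], and a homology cobordism does not change $G$ [St].

Reznikov's theorem was extended by Weigel [We] and by Kochloukova and Zalesskii [KZ]. The strongest earlier result known to us is due to Hillman and Kochloukova [HK, Theorem A]. For an orientable $PD_3$-group they show that exactly one of four cases occurs:
\roster
\item"(a)" $G$ is cyclic or quaternionic;
\item"(b)" $G$ is an orientable $PD_3$ group;
\item"(c)" the open subgroups of $G$ have unbounded deficiency;
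\item"(d)" $G$ is $\Z_p$ or $\Z/2\amalg\Z/2$.
\endroster
They leave open what the groups in case (c) are, and in particular whether $3<\operatorname{cd}G<\infty$ is possible. Theorem 9.2 determines these groups and excludes that possibility. It also gives a criterion for case (b) that involves only the cohomology of $M$ itself (Corollary 9.4), and a structure theorem for manifolds with boundary (Corollary 9.5).

The next result shows that the list in Theorem 9.2 is exact. Let $G_{(n)}$ denote the largest quotient of $G$ of lower $p$-central class at most $n$.

\proclaim{Theorem 10.2 (Realization)}
A finitely generated pro-$p$ group $G$ has a decomposition as in Theorem 9.2 if and only if for every $n$ there is a closed orientable three-manifold $M$ with $\pi_1(M)_{(n)}\cong G_{(n)}$.
\endproclaim

Sawin and Wood [SW] describe the limits of three-manifold groups by a nondegeneracy condition on cup products. What is new in Theorem 10.2 is the explicit list of the pro-$p$ groups satisfying that condition. We do not claim that each $P_j$ is itself the completion of a three-manifold group, and we do not treat non-orientable manifolds.

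Stallings deduced the sphere theorem from his theorem on ends, and we take the same route. For this we prove the following.

\proclaim{Theorem 6.2 (Ends)}
A finitely generated pro-$p$ group $G$ satisfies $H^1(G,\F_p[[G]])\ne0$ if and only if it splits nontrivially over a finite subgroup, as an amalgamated free pro-$p$ product or a pro-$p$ HNN-extension.
\endproclaim

Ends of pro-$p$ groups were introduced by Korenev [Ko], and the ``if'' part is in [CZ]. The torsion-free case and a virtual form of the general case are stated in Wingberg's preprint [Wi, Theorem 2], with an argument based on summands of the augmentation ideal. Later work still describes the problem as open (see [Za]). We therefore make no use of [Wi] and give a complete proof by a different method.

Theorem 6.2 alone does not give Theorem 9.2. A splitting over a finite group need not be free, and accessibility of finitely presented pro-$p$ groups is, as far as we know, open [Wk]. Section 8 overcomes both difficulties. Its analysis of centralizers is modelled on Crisp's results for discrete Poincar\'e complexes [Cr].

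\head 1. Preliminary results on pro-$p$ groups \endhead

\demo{1.1 Conventions}
Put $k=\F_p$. Apart from fundamental groups of spaces and groups explicitly called abstract, all groups are pro-$p$. Subgroups are closed, maps are continuous, and modules are pro-$p$ left modules.

Homology commutes with inverse limits of modules. So do $H^0$ and $H^1$ if the group is finitely generated, and $H^2$ if it is finitely presented. In these ranges, long exact sequences and cap products for pro-$p$ modules are obtained from the case of finite modules by passing to the limit.

A {\it $PD_3$ group} is an infinite pro-$p$ group $G$ such that the groups $H^i(G,k)$ are finite and vanish for $i>3$, $H^3(G,k)\cong k$, and the cup product $H^1\times H^2\to H^3$ is a perfect pairing [Se, I.4.5]. It is {\it orientable} if a generator of $H_3(G,k)$ lifts to $H_3(G,\Z_p)$. Equivalently, $G$ acts trivially on its dualizing module.

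We write $E(G)=H^1(G,k[[G]])$, and $\epsilon:E(G)\to H^1(G,k)$ for the map induced by the augmentation. If $G$ is finite, then $E(G)=0$ and $k[G]^G$ is spanned by the sum of the elements of $G$. If $G$ is infinite, then $k[[G]]^G=0$.
\enddemo

\proclaim{Lemma (1.2)}
Let $G$ be finitely generated.
\roster
\item"1)" If $L\le G$ is finitely generated and $E(L)=0$, then $H^1(L,k[[G]])=0$.
\item"2)" If $E(G)\ne0$, then $\epsilon:E(U)\to H^1(U,k)$ is nonzero for some open subgroup $U$.
\endroster
\endproclaim

\demo{Proof}
As an $L$-module, $k[[G]]$ is a product of copies of $k[[L]]$. This gives 1).

A nonzero element of $E(G)$ stays nonzero in $H^1(G,k[G/U])\cong H^1(U,k)$ for some open normal $U$. This isomorphism restricts to $U$ and takes the coefficient of the trivial coset. The resulting map of $U$-modules $k[[G]]\to k$ is the projection to $k[[U]]$ followed by the augmentation. This gives 2). \QED
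\enddemo

\demo{1.3 Free products}
A nontrivial group is {\it indecomposable} if it is not a free product of two nontrivial groups. The minimal number of generators is additive under $\amalg$, so a finitely generated group is a free product of finitely many indecomposable groups.

We use the Kurosh theorem of Herfort and Ribes [HR, Theorem 4.4]. It says that a finitely generated subgroup of $A\amalg B$ is the free product of a free pro-$p$ group and of its intersections with some conjugates of $A$ and $B$. In particular, {\it a finitely generated indecomposable subgroup not isomorphic to $\Z_p$ is conjugate into $A$ or $B$.} The indecomposable factors other than $\Z_p$ are unique up to order and conjugacy; see [WZ, \S3].

Free decompositions pass to limits, as the next lemma shows. Compare the limiting arguments in [WZ] and [CZ].
\enddemo

\proclaim{Lemma (1.4)}
Let $G$ be finitely generated, and let $K_n$ be normal subgroups such that every open subgroup contains all but finitely many of them. Suppose that $G/K_n=A_n\amalg B_n$. After passing to a subsequence, there is a decomposition $G=A\amalg B$ with the following property. For every open normal $U$ and all large $n$, the images of $A$ and $B$ in $G/U$ equal those of $A_n$ and $B_n$ respectively.
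\endproclaim

\demo{Proof}
There are countably many $U$, and each $G/U$ is finite. A diagonal argument gives a subsequence along which the images of $A_n$ and $B_n$ in each $G/U$ are eventually constant. Their inverse limits are subgroups $A$ and $B$ which together generate $G$.

Let $f:A\to P$ and $g:B\to P$ be homomorphisms to a finite $p$-group. They factor through the images of $A$ and $B$ in some $G/U$. For large $n$ they therefore define maps $A_n\to P$ and $B_n\to P$, and hence a homomorphism $h_n:G\to G/K_n\to P$. Since $\operatorname{Hom}(G,P)$ is finite, $h_n=h$ for infinitely many $n$.

Let $U'\le U\cap\ker h$ be open and normal. Take $n$ with $h_n=h$ so large that $A$ and $A_n$ have the same image in $G/U'$, and likewise $B$ and $B_n$. Then $h$ agrees with $f$ on $A$ and with $g$ on $B$. This is the universal property of $A\amalg B$. \QED
\enddemo

\demo{1.5 Virtually free groups}
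By Herfort and Zalesskii [HZ, Theorem 1.1], a finitely generated virtually free pro-$p$ group $\Gamma$ is the fundamental pro-$p$ group of a finite graph of finite $p$-groups $\Gamma_v,\Gamma_e$. We always take the vertex groups embedded in $\Gamma$, so that the abstract fundamental group also embeds in $\Gamma$. We always take the graph {\it reduced}: unless $e$ is a loop, $\Gamma_e$ is proper in both adjacent vertex groups.

The following facts are standard [Ri]. The group $\Gamma$ acts on a pro-$p$ tree whose vertex and edge stabilizers are the conjugates of the $\Gamma_v$ and $\Gamma_e$. A finite subgroup fixes a vertex, and a subgroup fixing two vertices fixes an edge. For every module $W$ there is a natural exact Mayer--Vietoris sequence
$$\bigoplus_e W^{\Gamma_e}\overset\partial\to\longrightarrow H^1(\Gamma,W)\longrightarrow\bigoplus_vH^1(\Gamma_v,W).\tag MV$$
For $W=k$, the map $\partial$ regards $(c_e)$ as a 1-cochain on the finite graph and pulls back its class.
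\enddemo

\proclaim{Lemma (1.6)}
Every edge stabilizer has infinite centralizer in $\Gamma$.
\endproclaim

\demo{Proof}
We follow [WZ, \S3]. Let $C$ be the stabilizer of an edge of the abstract Bass--Serre tree, and let $A$ and $B$ be the stabilizers of its endpoints.

Suppose $C$ is proper in both. Normalizers grow in finite $p$-groups, so there are $a\in A\setminus C$ and $b\in B\setminus C$ normalizing $C$. The element $ab$ has infinite order. Otherwise the edge lies over a loop and $A=C=B$, so the stable letter normalizes $C$.

In both cases the normalizer of $C$ is infinite. Since $\operatorname{Aut}C$ is finite, the centralizer is infinite too. \QED
\enddemo

\head 2. A Taylor formula for group algebras \endhead

\demo{2.1}
Let $\Lambda=k[[G]]$ and $T_n=k[[G^{n+1}]]$. Write a tuple $(g_0,\dots,g_n)$ as a word $g_0\tau g_1\tau\cdots\tau g_n$. Concatenation of words makes
$$T=\prod_{n\ge0}T_n$$
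a profinite algebra, with $T_0=\Lambda$ and closed ideals $T_{\ge n}$.

A linear map $\delta:\Lambda\to T_m$ is a {\it derivation} if $\delta(ab)=\delta(a)b+a\delta(b)$. For $m=1$ these are the double derivations of noncommutative geometry. Their interpretation as first-order deformations inside a free product with $k[\tau]$ is used in [GS]. We need them to extend to all orders, in characteristic $p$.
\enddemo

\proclaim{Lemma (2.2)}
Let $m\ge1$ and let $\delta:\Lambda\to T_m$ be a derivation. There is an algebra homomorphism $\theta_\delta:\Lambda\to T$ with $\theta_\delta(a)\equiv a+\delta(a)$ modulo $T_{\ge m+1}$.
\endproclaim

\demo{Proof}
Define a continuous linear operator $D$ on $T$ by applying $\delta$ to the first letter only:
$$D(g_0\tau g_1\cdots\tau g_n)=\delta(g_0)\tau g_1\cdots\tau g_n.$$
For $a\in\Lambda$, $z\in T_{\ge1}$ and $y\in T$ we have
$$D(ay)=\delta(a)y+aD(y),\qquad D(zy)=D(z)y.$$
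Since $D$ raises degree by $m$, the operator $1-D$ is invertible. Put
$$\theta(a)=(1-D)^{-1}a=a+Da+D^2a+\cdots.$$
Write $\theta(a)=a+z$. Then $z\in T_{\ge1}$ and $z=D\theta(a)=\delta(a)+Dz$. Hence
$$\align
D\bigl(\theta(a)\theta(b)\bigr)&=\delta(a)\theta(b)+aD\theta(b)+D(z)\theta(b)\\
&=z\theta(b)+a\bigl(\theta(b)-b\bigr)=\theta(a)\theta(b)-ab.
\endalign$$
So $(1-D)(\theta(a)\theta(b))=ab$, which says that $\theta(a)\theta(b)=\theta(ab)$. Also $\theta(1)=1$, because $\delta(1)=0$. \QED
\enddemo

\proclaim{Proposition (2.3)}
Let $n\ge1$. Every algebra homomorphism $\phi:\Lambda\to T/T_{\ge n}$ which is the identity modulo $T_{\ge1}$ lifts to a homomorphism $\Lambda\to T$.
\endproclaim

\demo{Proof}
For $1\le m\le n$ we construct homomorphisms $\theta_m:\Lambda\to T$ congruent to $\phi$ modulo $T_{\ge m}$. Let $\theta_1$ be the inclusion.

Given $\theta_m$ with $m<n$, the difference $\phi-\theta_m$ modulo $T_{\ge m+1}$ is a derivation $\delta:\Lambda\to T_m$. Extend $\theta_m$ to an algebra endomorphism $\Theta$ of $T$ by
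$$\Theta(g_0\tau\cdots\tau g_j)=\theta_m(g_0)\tau\cdots\tau\theta_m(g_j).$$
It preserves each $T_{\ge j}$ and induces the identity on $T_{\ge j}/T_{\ge j+1}$. Therefore $\theta_{m+1}=\Theta\circ\theta_\delta$ is congruent to $\theta_m+\delta$, hence to $\phi$, modulo $T_{\ge m+1}$. \QED
\enddemo

\head 3. Lie powers of the regular module \endhead

\demo{3.1}
Let $\langle t\rangle\cong\Z_p$. Then
$$G\amalg\langle t\rangle=N\rtimes G,$$
where $N$ is the free pro-$p$ group on the profinite space of elements $t_g=gtg^{-1}$, $g\in G$. Define $\iota:G\amalg\langle t\rangle\to T^\times$ by $\iota(g)=g$ and $\iota(t)=1+\tau$. Then $\iota(t_g)=1+\tau_g$, where $\tau_g=g\tau g^{-1}$.

The map $(g_1,\dots,g_n;h)\mapsto\tau_{g_1}\cdots\tau_{g_n}h$ identifies $T_n$ with $k[[G^n\times G]]$. Conjugation by $g$ multiplies each $g_i$ on the left by $g$ and conjugates $h$. Let $W_n=k[[G^n]]$ be the submodule where $h=1$. Forgetting $h$ is a $G$-equivariant retraction $T_n\to W_n$.

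The restriction of $\iota$ to $N$ takes values in $\prod W_n$. It is the inverse limit of the Magnus embeddings of the free pro-$p$ groups on the finite sets $G/U$. Put
$$N_n=\{x\in N:\iota(x)-1\in T_{\ge n}\}.$$
For a free pro-$p$ group of finite rank, the Magnus embedding induces the Zassenhaus filtration. Its graded object is the restricted Lie subalgebra generated by the variables; see [La] or [DDMS, Chapters 11--12]. Passing to the limit, we obtain $\bigcap N_n=1$. Moreover, the leading term of $\iota(x)-1$ identifies $N_n/N_{n+1}$ with the closed span $L_n\subset W_n$ of the elements
$$[\tau_{g_1},\dots,\tau_{g_i}]^{p^j},\qquad ip^j=n,\quad g_1,\dots,g_i\in G.\tag*$$
Here the brackets are iterated ring commutators. In particular $N/N_2=k[[G]]$.
\enddemo

\proclaim{Lemma (3.2)}
If $G$ is torsion-free, then $L_n$ is a direct summand of the $G$-module $T_n$.
\endproclaim

\demo{Proof}
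It suffices to retract $W_n$ onto $L_n$. Let $Y$ be the quotient of $G^n$ by permutations of the coordinates. If $g$ fixes a point of $Y$, it permutes a nonempty finite subset of $G$ by left translation. Then $g$ has finite order, so $g=1$. Thus $G$ acts freely on $Y$, and $Y\to G\backslash Y$ has a continuous section [RZ, Lemma 5.6.5].

Let $Y_0$ be the image of the section and $X_0\subset G^n$ its preimage. Then $G^n\cong G\times X_0$, and
$$W_n=\Lambda\,\widehat\otimes\,k[[X_0]],$$
with $G$ acting on the first factor.

Each element $(*)$ is a linear combination of rearrangements of a single $n$-tuple, so it is supported over one point of $Y$. The set of these elements is $G$-invariant. Let $L^0\subset k[[X_0]]$ be the closed span of those supported over $Y_0$. It follows that $L_n=\Lambda\,\widehat\otimes\,L^0$.

A closed subspace of a profinite vector space has a closed complement, so there is a linear retraction $r:k[[X_0]]\to L^0$. Then $1\otimes r$ is the required retraction. \QED
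\enddemo

\head 4. Ends of torsion-free groups \endhead

A 1-cocycle $d:G\to k[[G]]$ is the same thing as a homomorphic section $g\mapsto(d(g),g)$ of $(N/N_2)\rtimes G\to G$.

\proclaim{Proposition (4.1)}
If $G$ is torsion-free, every such section lifts to a homomorphic section $\sigma:G\to N\rtimes G$.
\endproclaim

\demo{Proof}
It is enough to lift a section $\sigma_n:G\to(N/N_n)\rtimes G$ one step, for each $n\ge2$. The map $\iota$ gives a morphism of extensions
$$\CD
L_n @>>> (N/N_{n+1})\rtimes G @>>> (N/N_n)\rtimes G\\
@VVV @VVV @VVV\\
T_n @>>> (T/T_{\ge n+1})^\times @>>> (T/T_{\ge n})^\times.
\endCD$$
Let $o\in H^2(G,L_n)$ be the obstruction to lifting $\sigma_n$, in continuous cochain cohomology. Its image in $H^2(G,T_n)$ is the obstruction to lifting $\iota\sigma_n$ in the lower row.

The map $\iota\sigma_n$ extends to an algebra homomorphism $\Lambda\to T/T_{\ge n}$ which is the identity modulo $T_{\ge1}$. By Proposition 2.3 it lifts, so the image of $o$ vanishes. By Lemma 3.2 the map $H^2(G,L_n)\to H^2(G,T_n)$ is injective. Hence $o=0$. \QED
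\enddemo

\proclaim{Theorem (4.2)}
Let $G$ be finitely generated, torsion-free, indecomposable and not isomorphic to $\Z_p$. Then $E(G)=0$.
\endproclaim

\demo{Proof}
Let $d:G\to k[[G]]$ be a cocycle, and let $\sigma:G\to G\amalg\langle t\rangle$ be given by Proposition 4.1. The subgroup $\sigma(G)$ is isomorphic to $G$, so by 1.3 it is conjugate into a free factor. It cannot be conjugate into $\langle t\rangle$. Hence $\sigma(G)\subset xGx^{-1}$, and we may take $x\in N$.

Projecting to $G$ shows that $\sigma(g)=xgx^{-1}$ for all $g$. Thus $d(g)=\bar x-g\bar x$, where $\bar x$ is the class of $x$ in $N/N_2$. So $d$ is a coboundary. \QED
\enddemo

\head 5. Virtually free approximations \endhead

To handle torsion we pass to virtually free quotients of $G$ on which the relevant cocycles are still defined.

\demo{5.1}
Let $V$ be finitely generated. Call a normal subgroup $K$ {\it negligible} if, for every cocycle $d:V\to k[[V]]$, the composite $\bar d:V\to k[[V/K]]$ vanishes on $K$. In that case $\bar d$ is a cocycle on $V/K$.

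The zero set of a cocycle is a closed subgroup. Hence the subgroup $K(V)$ generated by all negligible subgroups is negligible. It is characteristic in $V$.
\enddemo

\proclaim{Lemma (5.2)}
The group $V/K(V)$ is a free pro-$p$ group.
\endproclaim

\demo{Proof}
Put $\bar V=V/K(V)$, and let $L\le\bar V$ be finitely generated with $E(L)=0$. We claim that $L=1$. Let $K'\le V$ be the preimage of the normal closure of $L$.

By Lemma 1.2, each $\bar d$ has the form $\bar d(l)=(l-1)b$ on $L$. So its image $d':\bar V\to k[[V/K']]$ vanishes on $L$. Since $K'$ acts trivially on this module, $d'(glg^{-1})=g\,d'(l)=0$ for $l\in L$. Thus $d'$ vanishes on the normal closure of $L$. So $K'$ is negligible, and $L=1$.

Taking $L$ finite shows that $\bar V$ is torsion-free. Theorem 4.2 then shows that each indecomposable free factor of $\bar V$ is isomorphic to $\Z_p$. \QED
\enddemo

\demo{5.3}
For an open normal subgroup $V$ of a finitely generated group $G$, put
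$$G_V=G/K(V).$$
This group has the open free subgroup $V/K(V)$, so 1.5 applies to it. A subgroup $S$ with $S\cap V=1$ embeds in $G_V$, and we also write $S$ for its image.
\enddemo

\proclaim{Lemma (5.4)}
Suppose $S\cap V=1$, where $S=1$ is allowed. Every cocycle $\phi:G\to k[[G/S]]$ induces a cocycle $\phi_V:G_V\to k[[G_V/S]]$.
\endproclaim

\demo{Proof}
The group $V$ acts freely on $G/S$ with finitely many orbits. So $k[[G/S]]$ is a finite sum of copies of $k[[V]]$, and $k[[G_V/S]]$ is the corresponding sum of copies of $k[[V/K(V)]]$. By the definition of $K(V)$, the composite $G\to k[[G_V/S]]$ vanishes on $K(V)$. \QED
\enddemo

\proclaim{Lemma (5.5)}
Let $\Gamma$ be finitely generated and virtually free, and let $S\le\Gamma$ have order $p$. If $\phi\in H^1(\Gamma,k[[\Gamma/S]])$ restricts to zero on $S$, then $\phi$ lifts to $H^1(\Gamma,\Z_p[[\Gamma/S]])$.
\endproclaim

\demo{Proof}
The class $\phi$ restricts to zero on every conjugate of $S$. We first show that it restricts to zero on each vertex group $\Gamma_v$.

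Since $\Gamma_v$ has finitely many subgroups, compactness gives the following for every sufficiently small open normal $U$: a subgroup of $\Gamma_v$ that is conjugate into $US$ is conjugate into $S$. So the stabilizers in $\Gamma_v$ of the points of $\Gamma/US$ are trivial or conjugate to $S$. By Shapiro's lemma, a class in $H^1(\Gamma_v,k[\Gamma/US])$ is zero if its restrictions to these stabilizers are zero. Passing to the limit over $U$ gives $\phi|_{\Gamma_v}=0$.

By (MV), $\phi=\partial(w_e)$ with $w_e\in k[[\Gamma/S]]^{\Gamma_e}$. The invariants of a finite permutation module are spanned by orbit sums, so they lift from $k$ to $\Z_p$. By compactness, each $w_e$ lifts to $\Z_p[[\Gamma/S]]^{\Gamma_e}$. Applying $\partial$ to these lifts gives a lift of $\phi$. \QED
\enddemo

\head 6. Ends in the presence of torsion \endhead

This section completes the theorem on ends. The later sections do not depend on it.

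\proclaim{Theorem (6.1)}
Let $G$ be finitely generated, and let $\alpha\in H^1(G,k)$ be a nonzero element of $\epsilon(E(G))$. Then $G=A\amalg B$ with $A\cong\Z_p$ and $\alpha(B)=0$.
\endproclaim

\demo{Proof}
Suppose first that $G=\Gamma$ is virtually free. By Lemma 1.2 and (MV), every element of $E(\Gamma)$ has the form $\partial(w_e)$ with $w_e\in k[[\Gamma]]^{\Gamma_e}$. Each $w_e$ is a norm from $\Gamma_e$, so its augmentation is zero unless $\Gamma_e=1$. Hence $\alpha=\partial(c_e)$, where $c_e=0$ whenever $\Gamma_e\ne1$.

Delete the edges with trivial group, and let $B_1,\dots,B_s$ be the fundamental groups of the remaining components. Then $\Gamma=F\amalg B_1\amalg\dots\amalg B_s$ with $F$ free, and $\alpha$ vanishes on each $B_i$. Choose a basis of $F$ with exactly one element outside $\ker\alpha$. This gives the decomposition.

In general, let $V_n$ be a decreasing sequence of open normal subgroups with trivial intersection. By Lemma 5.4 with $S=1$, the class $\alpha$ descends to an element of $\epsilon(E(G_{V_n}))$. So $G_{V_n}=A_n\amalg B_n$ with $A_n\cong\Z_p$ and $\alpha(B_n)=0$.

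Lemma 1.4 gives $G=A\amalg B$ with $A$ procyclic and $\alpha(B)=0$. Then $\alpha(A)\ne0$. By Lemma 1.2, $\alpha$ vanishes on finite subgroups. Hence $A\cong\Z_p$. \QED
\enddemo

\proclaim{Theorem (6.2) (Ends)}
A finitely generated pro-$p$ group $G$ satisfies $E(G)\ne0$ if and only if it splits nontrivially over a finite subgroup.
\endproclaim

\demo{Proof}
The ``if'' part is proved in [CZ]. Suppose $E(G)\ne0$. By Lemma 1.2 and Theorem 6.1, some open subgroup has the form $\Z_p\amalg B$.

If $B=1$, then $G$ is infinite and virtually free, so its reduced graph of finite groups has an edge. If $B\ne1$, we apply [WZ, Theorem A]: a finitely generated pro-$p$ group with an open subgroup that is a nontrivial free product splits over a finite subgroup. \QED
\enddemo

\head 7. The duality condition \endhead

\demo{7.1}
The only property of a three-manifold that we shall use is the following. It is the pro-$p$ form of the nondegeneracy condition in [SW, Theorem 1.4].

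\medskip\noindent
{\bf (D)} {\it $G$ is finitely generated, and there is $\mu\in H_3(G,\Z_p)$ such that for every nonzero $\beta\in H^2(G,k)$ some $\alpha\in H^1(G,k)$ has $\langle\alpha\cup\beta,\mu\rangle\ne0$.}

\medskip\noindent
Equivalently, the cap product $\mu\cap:H^2(G,k)\to H_1(G,k)$ is injective. Dually, $\mu\cap:H^1(G,k)\to H_2(G,k)$ is surjective. In particular $H_2(G,k)$ is finite, so $G$ is finitely presented.
\enddemo

\proclaim{Lemma (7.2)}
Let $M$ be as in Theorem 9.2. The pro-$p$ completion $G$ of $\pi_1(M)$ satisfies (D), with $\mu$ the image of $[M]$.
\endproclaim

\demo{Proof}
The map $H^i(G,k)\to H^i(M,k)$ is bijective for $i=1$ and injective for $i=2$. Now apply Poincar\'e duality in $M$. \QED
\enddemo

\proclaim{Lemma (7.3)}
The group $A\amalg B$ satisfies (D) if and only if $A$ and $B$ both do.
\endproclaim

\demo{Proof}
In positive degrees, the homology and cohomology of $A\amalg B$ with trivial coefficients are the direct sums of those of $A$ and $B$. By naturality,
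$$(\mu_A,\mu_B)\cap(\alpha_A,\alpha_B)=(\mu_A\cap\alpha_A,\ \mu_B\cap\alpha_B).$$
The lemma follows. \QED
\enddemo

\proclaim{Lemma (7.4)}
Assume (D). For every module $W$, the map $\mu\cap:H^1(G,W)\to H_2(G,W)$ is surjective and the map $\mu\cap:H^2(G,W)\to H_1(G,W)$ is injective.
\endproclaim

\demo{Proof}
Both assertions hold for $W=k$. An exact sequence $0\to W'\to W\to W''\to0$ of finite modules gives a diagram with exact rows, commutative up to sign, in which we omit $G$:
$$\matrix
H^1W'&\to&H^1W&\to&H^1W''&\to&H^2W'&\to&H^2W&\to&H^2W''\\
\downarrow&&\downarrow&&\downarrow&&\downarrow&&\downarrow&&\downarrow\\
H_2W'&\to&H_2W&\to&H_2W''&\to&H_1W'&\to&H_1W&\to&H_1W''.
\endmatrix$$
By the two four lemmas, the pair of assertions for $W'$ and $W''$ implies the pair for $W$. Induction on length proves them for finite modules. All groups in the diagram are finite, so both assertions pass to inverse limits. \QED
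\enddemo

\proclaim{Proposition (7.5)}
A finite group $Q$ satisfying (D) is cyclic or generalized quaternion.
\endproclaim

\demo{Proof}
Let $A\le Q$ and take $W=\Z_p[Q/A]$ in Lemma 7.4. By Shapiro's lemma, $H^1(A,\Z_p)=0$ maps onto $H_2(A,\Z_p)$. Since $H_2(\Z/p\times\Z/p,\Z_p)\ne0$, the group $Q$ has no subgroup $\Z/p\times\Z/p$. Such a $p$-group is cyclic or generalized quaternion. \QED
\enddemo

The following criterion is close to those of [KZ]. We prove it in the form needed here.

\proclaim{Proposition (7.6)}
If $G$ is infinite, satisfies (D) and has $E(G)=0$, then $G$ is an orientable $PD_3$ group.
\endproclaim

\demo{Proof}
Put $\Lambda=k[[G]]$. We have $H^0(G,\Lambda)=H^1(G,\Lambda)=0$, and $H_i(G,\Lambda)=0$ for $i>0$. Let $W$ be a finitely generated $\Lambda$-module, and choose an exact sequence $0\to W'\to\Lambda^m\to W\to0$.

The connecting map $H^1(G,W)\to H^2(G,W')$ is injective, and so is $\mu\cap:H^2(G,W')\to H_1(G,W')$. Up to sign, their composite factors through $\mu\cap:H^1(G,W)\to H_2(G,W)$. This last map is therefore injective, and by Lemma 7.4 it is bijective.

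If $W'$ is also finitely generated, we may apply this conclusion to $W'$. It shows that $\mu\cap$ gives an isomorphism
$$H^0(G,W)\cong H^1(G,W')\cong H_2(G,W')\cong H_3(G,W).$$
Since $G$ is finitely presented, this applies to $W=k$ and to the augmentation ideal $W=I$. For $W=k$ we find that $H_3(G,k)\cong k$ is generated by the reduction of $\mu$. For $W=I$ we find
$$H_4(G,k)\cong H_3(G,I)\cong H^0(G,I)=0,$$
so $\operatorname{cd}G=3$. Finally, the bijection $\mu\cap:H^1(G,k)\to H_2(G,k)$ says that the cup product $H^1\times H^2\to H^3$ is perfect. \QED
\enddemo

\head 8. Torsion elements and finite free factors \endhead

We now show that (D) determines the centralizer of an element of order $p$ in all the approximations $G_V$ at once.

\proclaim{Proposition (8.1)}
Assume (D), and let $S\le G$ have order $p$. Then its centralizer $Z=C_G(S)$ is finite. For every open normal $V$ with $V\cap S=1$, the projection $G\to G_V$ maps $Z$ isomorphically onto $Z_V=C_{G_V}(S)$.
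\endproclaim

\demo{Proof}
By Shapiro's lemma, $H_2(G,k[[G/S]])=H_2(S,k)\cong k$. By Lemma 7.4 there is $\phi\in H^1(G,k[[G/S]])$ with $\mu\cap\phi\ne0$. Fix $V$ as in the statement, and let $\phi_V$ be given by Lemma 5.4.

{\it Step 1: the restriction of $\phi_V$ to $S$ is nonzero.} Suppose it is zero. By Lemma 5.5, $\phi_V$ lifts to coefficients $\Z_p[[G_V/S]]$. Projecting $G_V/S$ onto $G/VS$, we see that the image $\phi'$ of $\phi$ in $H^1(G,k[G/VS])$ lifts to coefficients $\Z_p[G/VS]$. Hence
$$\mu\cap\phi'\in H_2(G,k[G/VS])=H_2(VS,k)$$
comes from $H_2(VS,\Z_p)$.

On the other hand, $\mu\cap\phi'$ is the image of $\mu\cap\phi$ under $H_2(S,k)\to H_2(VS,k)$. Apply the retraction $VS\to S$. It follows that $\mu\cap\phi$ comes from $H_2(S,\Z_p)=0$, a contradiction.

{\it Step 2: comparison of centralizers.} Fix a generator of $S$. For a profinite $S$-space $X$ there is a natural isomorphism $H^1(S,k[[X]])\cong k[[X^S]]$. This is clear for finite $X$ and follows in general by taking limits. In a pro-$p$ group the normalizer of $S$ equals its centralizer. So the fixed sets of $S$ in $G/S$ and $G_V/S$ are $Z/S$ and $Z_V/S$.

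The restrictions of $\phi$ and $\phi_V$ to $S$ are thus elements
$$\rho\in k[[Z/S]],\qquad\rho_V\in k[[Z_V/S]],$$
and $\rho_V$ is the image of $\rho$. Both are nonzero by Step 1. Inner automorphisms act trivially on cohomology, so $\rho$ is invariant under left multiplication by $Z$, and $\rho_V$ under left multiplication by $Z_V$.

By 1.1, the groups $Z/S$ and $Z_V/S$ are therefore finite, and $\rho$ and $\rho_V$ are nonzero multiples of the sums of their elements. The map $Z/S\to Z_V/S$ sends the first sum to the sum over the image, multiplied by the order of the kernel. This order is a power of $p$. Hence the kernel is trivial and the image is all of $Z_V/S$. \QED
\enddemo

\proclaim{Theorem (8.2)}
Assume (D). Every subgroup $S$ of order $p$ lies in a finite free factor of $G$.
\endproclaim

\demo{Proof}
Let $Z=C_G(S)$, which is finite. Take an open normal $V$ with $V\cap Z=1$, and let $\Gamma=G_V$ act on its tree as in 1.5. We first record a consequence of Proposition 8.1 and Lemma 1.6:

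\medskip\noindent
$(\dagger)$ {\it If $S'\le G$ has order $p$ and $S'\cap V=1$, then the image of $S'$ in $\Gamma$ fixes no edge, and so fixes exactly one vertex.}

\medskip\noindent
Indeed, this image has finite centralizer, while every subgroup of an edge stabilizer has infinite centralizer.

Let $v$ be the vertex fixed by $S$. Choose a central subgroup of order $p$ in its stabilizer $\Gamma_v$. It centralizes $S$, so by Proposition 8.1 it is the image of a subgroup $S'\le Z$ of order $p$. Put $Q=C_G(S')$. Then $Q$ contains $S$. By Proposition 8.1 applied to $S'$, it is finite and maps isomorphically onto $C_\Gamma(S')$.

The group $C_\Gamma(S')$ contains $\Gamma_v$. It also fixes $v$, since $v$ is the only vertex fixed by $S'$. Hence $Q$ maps isomorphically onto $\Gamma_v$.

Now $Q\cap V$ is a finite group which embeds in the free group $V/K(V)$, so $Q\cap V=1$. Therefore $(\dagger)$ applies to every subgroup of order $p$ in $Q$. It follows that all edges at $v$ have trivial stabilizer. So $\Gamma_v$, the image of $Q$, is a free factor of $\Gamma$.

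Let $V$ run through a decreasing sequence with trivial intersection. There are only finitely many possible $S'\le Z$, so along a subsequence $Q$ is independent of $V$. Lemma 1.4 gives $G=A\amalg B$, where $A$ and $Q$ have the same image in every finite quotient of $G$. Thus $A=Q$. \QED
\enddemo

\head 9. The structure of the pro-$p$ completion \endhead

\proclaim{Theorem (9.1)}
A pro-$p$ group satisfies (D) if and only if it is a free product of finitely many groups, each of which is $\Z_p$, finite cyclic, generalized quaternion, or an orientable $PD_3$ group.
\endproclaim

\demo{Proof}
Each group in the list satisfies (D). For $\Z_p$ we have $H^2=0$. The finite groups are fundamental groups of spherical space forms, so Lemma 7.2 applies. For an orientable $PD_3$ group, (D) follows from the definition. By Lemma 7.3, their free products satisfy (D).

Conversely, by 1.3 and Lemma 7.3 it suffices to treat an indecomposable group $G$ satisfying (D). If $G$ has torsion, it is finite by Theorem 8.2, and Proposition 7.5 applies. If $G$ is torsion-free and not isomorphic to $\Z_p$, then $E(G)=0$ by Theorem 4.2, and Proposition 7.6 applies. \QED
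\enddemo

\proclaim{Theorem (9.2) (Pro-$p$ prime decomposition)}
Let $M$ be a closed connected orientable three-manifold, or an orientable three-dimensional Poincar\'e complex with finitely generated fundamental group. The pro-$p$ completion of $\pi_1(M)$ is
$$G=F\amalg Q_1\amalg\dots\amalg Q_m\amalg P_1\amalg\dots\amalg P_n,$$
with $F$ free of finite rank, each $Q_i$ nontrivial finite cyclic or generalized quaternion, and each $P_j$ an orientable $PD_3$ group. The $Q_i$ and $P_j$ are unique up to order and conjugacy.
\endproclaim

\demo{Proof}
Existence follows from Lemma 7.2 and Theorem 9.1. Finite groups are indecomposable. So are $PD_3$ groups: in a nontrivial free product with $H^3\cong k$, the classes in $H^1$ of the factor with $H^3=0$ pair trivially with all of $H^2$. Uniqueness now follows from 1.3. \QED
\enddemo

\proclaim{Corollary (9.3)}
The group $G$ is virtually torsion-free, of virtual cohomological dimension $0$, $1$ or $3$. In particular $\operatorname{cd}G\in\{0,1,3,\infty\}$.
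\endproclaim

\demo{Proof}
By the Kurosh theorem, the kernel of $G\to Q_1\times\dots\times Q_m$ is a free product of a free group and conjugates of the $P_j$. \QED
\enddemo

\proclaim{Corollary (9.4)}
Suppose $\dim H^1(M,k)\ge3$. Then $G$ is a $PD_3$ group if and only if it is not a nontrivial free product. This is the case under either of the following conditions.
\roster
\item"1)" Every covering of $M$ defined by an open subgroup of $G$ has first Betti number zero.
\item"2)" There is no decomposition $H^1(M,k)=H'\oplus H''$ into nonzero subspaces such that $a\cup b=0$ and $\beta(a)\cup b=0$ for all $a\in H'$, $b\in H''$. Here $\beta$ is the Bockstein.
\endroster
\endproclaim

\demo{Proof}
The groups $\Z_p$ and $Q_i$ need at most two generators, so the first assertion follows from Theorem 9.2.

Suppose $G=A\amalg B$ nontrivially. Then $G$ maps onto $\Z/p\amalg\Z/p$, which has an open free subgroup of positive rank. So 1) fails. Classes of positive degree pulled back from $A$ and from $B$ have zero product. So 2) fails, with $H'=H^1(A,k)$ and $H''=H^1(B,k)$. \QED
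\enddemo

Part 1) recovers Reznikov's theorem, in the form given in [We] and [KZ].

\proclaim{Corollary (9.5)}
Let $M$ be a compact connected orientable three-manifold with boundary. The pro-$p$ completion of $\pi_1(M)$ is a free product of finitely many groups of the types in Theorem 9.1 and duality groups of dimension 2.
\endproclaim

\demo{Proof}
Since $M$ is a retract of its double, the completion is a retract of a group as in Theorem 9.2. By 1.3, each of its indecomposable factors $H\not\cong\Z_p$ is conjugate into some $Q_i$ or $P_j$.

Subgroups of $Q_i$ are cyclic or generalized quaternion, and open subgroups of $P_j$ are orientable $PD_3$ groups. A subgroup of infinite index in $P_j$ has cohomological dimension at most 2 [Se, I.4.5]. In that case $H$ is not free, so $\operatorname{cd}H=2$. It is finitely presented, being a retract of a finitely presented group, and $E(H)=0$ by Theorem 4.2. Thus $H^i(H,k[[H]])=0$ for $i\ne2$, which means that $H$ is a duality group of dimension 2. \QED
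\enddemo

\head 10. Realization by three-manifolds \endhead

It remains to show that (D) characterizes the limits of three-manifold groups. This is essentially the pro-$p$ case of the description in [SW]. We give a direct surgery proof in the manner of Turaev [Tu].

\demo{10.1}
Put $\lambda_1=G$, $\lambda_{j+1}=\lambda_j^p[\lambda_j,G]$ and $G_{(j)}=G/\lambda_{j+1}$. For a finitely generated abstract group these quotients agree with those of its pro-$p$ completion. For $j\ge1$ let
$$R_j(G)=\ker\bigl(H^2(G_{(j)},k)\to H^2(G,k)\bigr).$$
The five-term exact sequence identifies $R_j(G)$ with the dual of $\lambda_{j+1}/\lambda_{j+2}$. Applying this also to $G_{(j+1)}$ shows that $R_j(G)=R_j(G_{(j+1)})$.

For $\nu\in H_3(G_{(j)},\Z_p)$ put
$$\operatorname{rad}\nu=\{\beta\in H^2(G_{(j)},k):\langle\alpha\cup\beta,\nu\rangle=0\text{ for all }\alpha\in H^1(G_{(j)},k)\}.$$
Every class in $H^2(G,k)$ is inflated from some $G_{(j)}$, and $H^1(G_{(j)},k)=H^1(G,k)$. So a class $\mu\in H_3(G,\Z_p)$, with images $\mu_j$, satisfies (D) if and only if
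$$\operatorname{rad}\mu_j=R_j(G)\qquad\text{for all }j\ge1.\tag**$$
\enddemo

\proclaim{Theorem (10.2) (Realization)}
A finitely generated pro-$p$ group $G$ has a decomposition as in Theorem 9.2 if and only if for every $n$ there is a closed orientable three-manifold $M$ with $\pi_1(M)_{(n)}\cong G_{(n)}$.
\endproclaim

\demo{Proof}
By Theorem 9.1, we may replace the first condition by (D).

Suppose the manifolds exist. Let $Y_n$ be the set of classes in the finite group $H_3(G_{(n)},\Z_p)$ whose images satisfy $(**)$ for all $j<n$. By Lemma 7.2 and 10.1, the fundamental class of the $n$-th manifold gives an element of $Y_n$. The $Y_n$ thus form an inverse system of nonempty finite sets. Any element of its limit is a class $\mu$ satisfying (D).

Conversely, assume (D) and fix $n\ge1$. Oriented bordism equals integral homology in dimension 3, and $H_3(G_{(n)},\Z)=H_3(G_{(n)},\Z_p)$. So $\mu_n$ is represented by a map $f:M\to BG_{(n)}$ from a closed connected oriented three-manifold. Taking connected sums with copies of $S^1\times S^2$, we may assume that $f$ is surjective on $\pi_1$. Among such pairs choose one with $\dim H_1(M,k)$ minimal.

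We claim that $f$ is injective on $H_1(\cdot\,,k)$. If not, take a nonzero class in the kernel. Since $\pi^p[\pi,\pi]$, where $\pi=\pi_1(M)$, maps onto the Frattini subgroup of $G_{(n)}$, this class is represented by a knot $\gamma$ with $f(\gamma)$ null-homotopic. Integral surgery on $\gamma$ gives a bordant map $M'\to BG_{(n)}$, still surjective on $\pi_1$.

Because $[\gamma]\ne0$, Poincar\'e duality gives a mod $p$ 2-cycle having intersection number 1 with $\gamma$. So the meridian of $\gamma$ is zero in $H_1(M\setminus\gamma,k)$. Hence $H_1(M',k)=H_1(M,k)/\langle[\gamma]\rangle$, contradicting minimality. This proves the claim.

Let $H$ be the pro-$p$ completion of $\pi$. The map $f$ induces surjections $H_{(j)}\to G_{(j)}$ for $j\le n$, and by the claim this is an isomorphism for $j=1$. Suppose it is an isomorphism for some $j<n$. It carries the image of $[M]$ to $\mu_j$, and $(**)$ holds for both $H$ and $G$. So
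$$R_j(H)\cong\operatorname{rad}\mu_j=R_j(G).$$
By 10.1, $H_{(j+1)}$ and $G_{(j+1)}$ have the same order, so the surjection between them is an isomorphism. By induction, $\pi_1(M)_{(n)}\cong G_{(n)}$. \QED
\enddemo

\head 11. References \endhead

\parindent=4.5em

\item{[Ag]} I. Agol, {\it The virtual Haken conjecture} (with an appendix by I. Agol, D. Groves and J. Manning), Doc. Math. 18 (2013).

\item{[CZ]} Z. Chatzidakis and P. Zalesskii, {\it Pro-$p$ groups acting on trees with finitely many maximal vertex stabilizers up to conjugation}, arXiv:2007.06867.

\item{[Cr]} J. Crisp, {\it The decomposition of 3-dimensional Poincar\'e complexes}, Comment. Math. Helv. 75 (2000).

\item{[DDMS]} J. Dixon, M. du Sautoy, A. Mann and D. Segal, {\it Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

\item{[GS]} V. Ginzburg and T. Schedler, {\it Free products, cyclic homology, and the Gauss--Manin connection} (with an appendix by B. Tsygan), arXiv:0803.3655.

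\item{[HK]} J. Hillman and D. Kochloukova, {\it Pro-$p$ completions of $PD_n$-groups}, arXiv:2205.06155.

\item{[HR]} W. Herfort and L. Ribes, {\it Subgroups of free pro-$p$-products}, Math. Proc. Cambridge Philos. Soc. 101 (1987), 197--206.

\item{[HZ]} W. Herfort and P. Zalesskii, {\it Virtually free pro-$p$ groups}, Publ. Math. IH\'ES 118 (2013), 193--211.

\item{[Ko]} A. Korenev, {\it Pro-$p$ groups with a finite number of ends}, Math. Notes 76 (2004).

\item{[KZ]} D. Kochloukova and P. Zalesskii, {\it Profinite and pro-$p$ completions of Poincar\'e duality groups of dimension 3}, Trans. Amer. Math. Soc. 360 (2008).

\item{[La]} M. Lazard, {\it Sur les groupes nilpotents et les anneaux de Lie}, Ann. Sci. \'Ecole Norm. Sup. 71 (1954).

\item{[My]} R. Myers, {\it Homology cobordisms, link concordances, and hyperbolic 3-manifolds}, Trans. Amer. Math. Soc. 278 (1983).

\item{[Re]} A. Reznikov, {\it Three-manifolds class field theory}, Selecta Math. 3 (1997); arXiv:dg-ga/9602006.

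\item{[Ri]} L. Ribes, {\it Profinite graphs and groups}, Springer, 2017.

\item{[RZ]} L. Ribes and P. Zalesskii, {\it Profinite groups}, 2nd ed., Springer, 2010.

\item{[Se]} J.-P. Serre, {\it Galois cohomology}, Springer, 1997.

\item{[St]} J. Stallings, {\it Homology and central series of groups}, J. Algebra 2 (1965).

\item{[SW]} W. Sawin and M. M. Wood, {\it Finite quotients of 3-manifold groups}, Invent. Math. 237 (2024); arXiv:2203.01140.

\item{[Tu]} V. Turaev, {\it Nilpotent homotopy types of closed 3-manifolds}, Lecture Notes in Math. 1060, Springer, 1984.

\item{[We]} Th. Weigel, {\it On profinite groups with finite abelianizations}, Selecta Math. 13 (2007).

\item{[Wi]} K. Wingberg, {\it On the theory of ends of a pro-$p$ group}, arXiv:1305.0634.

\item{[Wk]} G. Wilkes, {\it A sufficient condition for accessibility of pro-$p$ groups}, arXiv:2007.07681.

\item{[WZ]} Th. Weigel and P. Zalesskii, {\it Virtually free pro-$p$ products}, Israel J. Math. 221 (2017); arXiv:1305.4887.

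\item{[Za]} P. Zalesskii, {\it Infinitely generated virtually free pro-$p$ groups and $p$-adic representations}, arXiv:1810.00638.

\enddocument
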